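# Communication Separations for Randomized Truthful Auctions: Reaching the Largest Possible Gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a polynomial separation between randomized truthful combinatorial auctions and non-truthful protocols. Call a valuation *almost single-minded* if it lies within a factor $1+\varepsilon$ of a single-minded valuation on every bundle. For such bidders, one round of non-truthful communication gives a $\frac1{1+\varepsilon}$-approximation to the optimal welfare. We show that for any fixed $\varepsilon,\gamma>0$ and any $2\le n\le m^{1/2-\gamma}$, every *truthful-in-expectation* mechanism that beats the trivial $\frac1n$-approximation by a constant factor needs $\exp(m^{\Omega(1)})$ communication. The best truthful ratio with polynomial communication is therefore $\widetilde\Theta(m^{-1/2})$, the same as for arbitrary valuations. Up to logarithmic factors, no class of valuations can have a larger gap. To our knowledge, this is the first approximation gap of any size for truthful-in-expectation combinatorial auctions in the communication model.

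We also settle the power of universally truthful mechanisms for bidders who are each subadditive or single-minded, the class studied by Ron, Thomas, Weinberg and Zhang. The optimal ratio is $\widetilde\Theta(m^{-1/4})$, while non-truthful protocols achieve $\frac13$.

## 1 Introduction

**Background: Combinatorial Auctions.** A seller divides $m$ items among $n$ bidders who hold private valuations $v_i:2^{[m]}\to\mathbb R_{\ge0}$. She wants an allocation $(A_1,\dots,A_n)$ with high welfare $\sum_i v_i(A_i)$. Valuations can be too long to write down, so she must limit communication. Bidders can also lie, so she must provide incentives. A basic question of algorithmic mechanism design is how much welfare the second requirement costs once the first is imposed.

Two separations are known for the standard (ex-post) notion of truthfulness. For two XOS bidders, efficient truthful mechanisms cannot beat $\frac34-\frac1{240}$, while protocols achieve $\frac34$ [AKSW20]. For three bidders who are each subadditive or single-minded, efficient deterministic truthful mechanisms cannot beat about $0.366$, while protocols achieve $\frac12$ [RTWZ24]. Both gaps are small constants. The second separation does not extend to polynomially many bidders, where protocols are themselves limited to $\frac13$ [QWZ25].

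Both proofs use the taxation framework of [Dob16], which shows that an efficient mechanism can present only a limited number of menus. This is provably false for mechanisms that are truthful only *in expectation* [Dob16, Proposition C.9]. Such mechanisms are powerful: they match the best protocols for arbitrary valuations up to a constant [LS05], and they give an approximation scheme for multi-unit auctions [DD09]. Prior work was consistent with the possibility that they match protocols on every class of valuations.

**Our Contributions.** We show that they can fall as far behind as is possible. Let $\mathsf{SingleM}^\varepsilon$ be the class of valuations $v$ with $u\le v\le(1+\varepsilon)u$ for some single-minded $u$. When $\varepsilon=0$, the VCG mechanism is truthful, optimal, and communication-efficient. When $\varepsilon>0$, protocols lose only a factor $1+\varepsilon$. Our main result (Theorem 4.1) is that for every constant $\varepsilon>0$ and up to nearly $\sqrt m$ bidders, efficient truthful-in-expectation mechanisms do essentially no better than selling all items as one bundle.

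The table lists the best ratios with $\mathrm{poly}(m)$ communication, for $\sqrt m\le n\le\mathrm{poly}(m)$. All impossibility results in the last column are new, as is the mechanism behind the last row.

| Valuations | Protocols achieve | Notion of truthfulness | Best truthful ratio |
|---|---|---|---|
| $\mathsf{SingleM}^\varepsilon$ | $\frac1{1+\varepsilon}$ | in expectation, or universal | $\widetilde\Theta(m^{-1/2})$ |
| $\mathsf{SubAdd}+\mathsf{SingleM}$ (sums) | $\frac13$ | in expectation | $\widetilde O(m^{-1/4})$ |
| $\mathsf{SubAdd}\cup\mathsf{SingleM}$ | $\frac13$ | universal | $\widetilde\Theta(m^{-1/4})$ |

Efficient universally truthful mechanisms achieve $\frac1n$ and $\Omega(m^{-1/2})$ for *all* monotone valuations [DNS06]. So the first row is the largest possible gap, up to logarithmic factors. The lower bounds allow any number of rounds and unlimited computation. They do not require the protocol to compute payments.

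**Brief Overview of Approach.** We give each bidder a hidden chain of bundles $Q_1\subset Q_2\subset\cdots$, with different bidders' chains disjoint. A bidder of type $j$ has value $1$ for her *core* $Q_j$. She gets a *bonus* of $\varepsilon$ if she also receives one of a long list of extensions. One of these extensions is $Q_{j+1}\setminus Q_j$, but her valuation does not single it out.

A protocol can hand out the cores and ignore the bonuses. A truthful mechanism cannot, for two reasons that pull against each other.

- Type $j$ can claim to be type $j+1$, and whenever this wins her $Q_{j+1}$ she collects her own bonus. So if type $j+1$ often wins her core without her bonus, then type $j$ must enjoy noticeably higher utility than type $j+1$. Utilities are bounded, so this cannot happen at most steps of a long chain. Hence *almost every winner receives her bonus*.
- Giving two bidders their bonuses at once requires solving a large instance of set disjointness. Hence *at most about one bidder receives her bonus*.

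Together these leave about one winner, whereas the optimum has $n$.

### 1.1 Roadmap and Conclusions

Section 2 gives preliminaries. Section 3 builds the communication gadget and uses it to prove the universally truthful lower bound for $\mathsf{SubAdd}\cup\mathsf{SingleM}$. Section 4 proves the main result. Section 5 gives a mechanism matching the bound of Section 3.

Our results determine the worst-case cost of randomized truthfulness over all valuation classes. They also show that no general transformation from protocols to truthful mechanisms can lose less than $m^{1/2-o(1)}$ while keeping communication polynomial.

Our hard instances do use complementarities. We prove nothing for purely submodular, XOS or subadditive bidders, where the randomized gap is known to be at most $\mathrm{poly}(\log\log m)$. We also leave open whether truthfulness in expectation can beat $m^{-1/4}$ by a polynomial factor on $\mathsf{SubAdd}\cup\mathsf{SingleM}$.

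### 1.2 Related Work

**Communication Complexity of Truthful Combinatorial Auctions.** The closest results are the constant-factor separations of [AKSW20, RTWZ24]. The first also covers universally truthful mechanisms. Polynomial gaps are known under stronger requirements, namely for deterministic VCG-based mechanisms [QW24] and deterministic dominant-strategy mechanisms [DRV22, Qiu26]. Hiding compatible bundles in an instance of set disjointness is the standard method for non-truthful lower bounds [Nis02, NS06], and our gadget is of this kind.

**Randomized Truthful Combinatorial Auctions.** Universally truthful mechanisms achieve $\Omega(1/\log\log m)$ for XOS bidders [RS26] and $\Omega(1/(\log\log m)^3)$ for subadditive bidders [AKS21]. Our mechanism borrows random sampling from [DNS06] and multiplicative price updates from [BGN03, KV12]. Its analysis uses a sample-compression union bound, as in learning theory.

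**Query and Computational Complexity.** Polynomial lower bounds for randomized truthful auctions are known with value queries and with succinctly described valuations [Dob11, DV11, DV12]. They do not carry over to general communication. The idea of passing incentive constraints along a sequence of nested bundles appears in [DV11], and our chain is related to it. Valuations that are pointwise close to a simple class were studied, without incentives, in [RTV17].

## 2 Preliminaries

**Combinatorial auctions.** Valuations are monotone and satisfy $v(\emptyset)=0$. A randomized *auction rule* maps each profile $v$ to a random allocation $A(v)$ and random payments $p(v)$ with finite expectations. It is *truthful in expectation* if for all $i$, $v_i$, $v_i'$ and $v_{-i}$,
$$\mathbb E\big[v_i(A_i(v_i,v_{-i}))-p_i(v_i,v_{-i})\big]\ \ge\ \mathbb E\big[v_i(A_i(v_i',v_{-i}))-p_i(v_i',v_{-i})\big].$$
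It is *universally truthful* if it is a distribution over deterministic rules that satisfy this inequality. It is an *$\alpha$-approximation* if its expected welfare is at least $\alpha\cdot\mathrm{OPT}$ on every profile. We assume neither individual rationality nor nonnegative payments.

**Communication complexity and protocols.** Bidders write on a common blackboard and may use public and private coins. The transcript and public coins determine the allocation. The *cost* of a protocol is its expected number of bits on the worst profile. For lower bounds, we only require the protocol to output an allocation distributed as $A(v)$. For upper bounds, values have polynomially many bits, as usual. Logarithms are base $2$.

We use two published results.

**Theorem 2.1** ([KS92, Raz92]). *There is a constant $c_0>0$ such that the following holds for all $N\equiv3\pmod 4$. Alice and Bob hold $X,Y\subseteq[N]$ with $|X|=|Y|=\frac{N+1}4$ and $|X\cap Y|\le1$. Any public-coin protocol that decides whether $X\cap Y=\emptyset$ with error at most $\frac13$ uses at least $c_0N$ bits in the worst case.*

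**Theorem 2.2** ([Fei09]). *Let $v_1,\dots,v_n$ be subadditive. Let $x_{i,T}\ge0$ be weights that sum to at most $1$ for each bidder and for each item. Then some allocation has welfare at least $\frac12\sum_{i,T}x_{i,T}v_i(T)$. Moreover, a $\frac12$-approximation to the optimal welfare can be found with $\mathrm{poly}(m,n)$ communication.*

**Valuation classes.** Write $\mathrm I[\cdot]$ for an indicator. The class $\mathsf{SingleM}$ consists of the valuations $T\mapsto w\cdot\mathrm I[T\supseteq S]$ with $w\ge0$ and $S\ne\emptyset$. The class $\mathsf{SubAdd}$ consists of those with $v(S\cup T)\le v(S)+v(T)$ for all $S,T$. Any valuation whose values on nonempty sets lie in an interval $[a,2a]$ is subadditive. The class $\mathsf{SubAdd}+\mathsf{SingleM}$ consists of sums of one valuation of each kind. All our classes contain the zero valuation.

**Proposition 2.3.** *With $\mathrm{poly}(m,n)$ communication, non-truthful protocols achieve $\frac1{1+\varepsilon}$ on $\mathsf{SingleM}^\varepsilon$. They achieve $\frac13$ on $\mathsf{SubAdd}+\mathsf{SingleM}$, and hence on $\mathsf{SubAdd}\cup\mathsf{SingleM}$.*

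*Proof.* In the first case, each bidder announces a single-minded $u_i$ with $u_i\le v_i\le(1+\varepsilon)u_i$, and we output the optimal allocation for $u$.

In the second case, write $v_i=u_i+g_i$ with $u_i$ single-minded and $g_i$ subadditive. Output the better of an exact optimum for $u$ and a $\frac12$-approximation for $g$. The welfare is at least
$$\max\{\mathrm{OPT}(u),\tfrac12\mathrm{OPT}(g)\}\ \ge\ \tfrac13\big(\mathrm{OPT}(u)+\mathrm{OPT}(g)\big)\ \ge\ \tfrac13\mathrm{OPT}(v).\qquad\square$$

For the union class, this bound appears in [QWZ25].

## 3 Building Up To Our Main Result

### 3.1 Hidden Partitions

Fix $n\ge2$, a number of *layers* $L\ge1$, and an even $\Delta\ge4$ with $n^2L^2\Delta\le m$. Let $N$ be the largest integer with $N\le\binom{\Delta}{\Delta/2}$ and $N\equiv3\pmod4$. Then $N\ge2^\Delta/(2\Delta+2)$.

A *slot* is a pair $(i,\ell)$ of a bidder and a layer. For every two slots $(i,\ell)$ and $(i',\ell')$ with $i<i'$, set aside a separate *block* $B$ of $\Delta$ items, which these two slots *own*. Fix distinct subsets $H_1,\dots,H_N$ of $B$, each of size $\Delta/2$.

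Independently for each block, draw a uniformly random pair $X,Y\subseteq[N]$ of sets of size $\frac{N+1}4$ that have exactly one common element $a^*$. Then define:

- Slot $(i,\ell)$ has the *list* $\{H_a:a\in X\}$ and the *planted half* $H_{a^*}$.
- Slot $(i',\ell')$ has the list $\{B\setminus H_a:a\in Y\}$ and the planted half $B\setminus H_{a^*}$.

We call the outcome of all these random choices the *draw*. Let $P_{i,\ell}$ be the union of the planted halves of slot $(i,\ell)$.

**Definition 3.1.** A bundle $T$ *completes* a slot if, in every block that the slot owns, $T$ contains a set from the slot's list.

The sets $P_{i,\ell}$ are nonempty and pairwise disjoint, and $P_{i,\ell}$ completes $(i,\ell)$. So all slots can be completed at once. However, a protocol that sees only lists can rarely complete two.

**Lemma 3.2.** *Fix $\ell_1,\dots,\ell_n\in[L]\cup\{\bot\}$. Suppose each $v_i$ is a function only of the sets $P_{i,\ell}$ with $\ell\ne\ell_i$ and, if $\ell_i\neq\bot$, of the lists of slot $(i,\ell_i)$. Suppose also that $v_i$ lies in the protocol's domain whatever those lists are. Run a protocol of cost $C$, and let $W$ count the bidders $i$ with $\ell_i\ne\bot$ whose bundle completes $(i,\ell_i)$. Then, over the draw and the coins,*
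$$\mathbb E[W]\le1+\frac{\kappa n^2(C+2)}N,\qquad\text{where }\kappa=20/c_0.$$

*Proof.* Fix $i<i'$ with $\ell_i,\ell_{i'}\ne\bot$. Let $\sigma$ be the probability that both bidders are counted in $W$, and assume $\sigma>0$. Let $B$ be the block owned by $(i,\ell_i)$ and $(i',\ell_{i'})$, with sets $X$ and $Y$. The valuation $v_i$ depends on this block only through $X$, and $v_{i'}$ only through $Y$. No other valuation depends on it.

Suppose both bidders are counted. Then $A_i\supseteq H_a$ and $A_{i'}\supseteq B\setminus H_b$ for some $a\in X$ and $b\in Y$. The two bundles are disjoint, so $H_a\subseteq H_b$. These sets have equal size, so $a=b=a^*$ and $A_i\cap B=H_{a^*}$. Thus the allocation reveals $a^*$.

Now give Alice and Bob any input from Theorem 2.1. In one *trial*, they apply a public random permutation of $[N]$ to their sets and use the results as $X$ and $Y$ in block $B$. They draw all other blocks publicly and simulate the protocol, with Alice playing $i$ and Bob playing everyone else. If $A_i\cap B=H_a$ for some $a$, they exchange two bits to test whether $a\in X\cap Y$.

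A trial has expected cost at most $C+2$. It never succeeds on disjoint inputs. On intersecting inputs the permuted pair is uniform, so a trial succeeds with probability at least $\sigma$.

They run $\lceil3/\sigma\rceil\le4/\sigma$ trials and give up after $40(C+2)/\sigma$ bits. They answer "intersecting" only if a trial succeeds. By Markov's inequality, the error is at most $e^{-3}+\frac1{10}<\frac13$. Theorem 2.1 therefore gives $\sigma\le40(C+2)/(c_0N)$.

Finally, $W\le1+\binom W2$ always holds. Take expectations and sum the bound on $\sigma$ over all pairs. $\square$

### 3.2 A Lower Bound for Universally Truthful Mechanisms

Below, $K_0$ denotes a sufficiently large absolute constant.

**Theorem 3.3.** *Let $n\ge2$ and $m\ge K_0n^2\log n$. Every universally truthful mechanism for $n$ bidders in $\mathsf{SubAdd}\cup\mathsf{SingleM}$ with ratio greater than $6/\sqrt n$ has cost $\exp(\Omega(m/n^2))$.*

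*Proof.* Take $L=1$, and let $\Delta$ be the largest even integer that is at most $m/n^2$. Independently of each other and of the draw, make each bidder *flexible* with probability $\varphi=1/\sqrt{2n}$, and *rigid* otherwise. The valuations are
$$v_i^{\rm rigid}(T)=\mathrm I[T\supseteq P_{i,1}],\qquad v_i^{\rm flex}(T)=2\cdot\mathrm I[T\ne\emptyset]+2\cdot\mathrm I[T\text{ completes }(i,1)].$$
The first is single-minded and the second is subadditive. The optimal welfare is always at least $n$.

Fix the draw, the other bidders' valuations, and one deterministic truthful rule in the mechanism's support. Let $p_0,p_1,p_2$ be the payments of bidder $i$ when she reports the zero, rigid and flexible valuations. Let $T$ be her bundle under the flexible report.

Suppose that the rigid report wins $P_{i,1}$. Truthfulness gives three inequalities:

- The rigid type does not gain by reporting zero, so $1-p_1\ge-p_0$.
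- The zero type does not gain by reporting flexible, so $p_2\ge p_0$.
- The flexible type does not gain by reporting rigid, so $v_i^{\rm flex}(T)-p_2\ge4-p_1$.

Hence $v_i^{\rm flex}(T)\ge3$, which means that $T$ completes $(i,1)$. Averaging, we get
$$\Pr[A_i\supseteq P_{i,1}\mid i\text{ rigid}]\ \le\ \Pr[A_i\text{ completes }(i,1)\mid i\text{ flexible}].$$
Let $W$ count the flexible bidders who complete their slots. Summing over $i$, the rigid bidders contribute expected welfare at most $\mathbb E[W]/\varphi$. The flexible bidders contribute at most $4\varphi n$.

Suppose that $C+2\le N/(\kappa n^2)$. Condition on who is flexible, and apply Lemma 3.2 with $\ell_i=1$ for flexible bidders and $\ell_i=\bot$ for rigid ones. This gives $\mathbb E[W]\le2$. The expected welfare is then at most
$$2/\varphi+4\varphi n=4\sqrt{2n}<6\sqrt n.$$
So a ratio above $6/\sqrt n$ forces $C>N/(\kappa n^2)-2$. By the assumption on $m$, this is $\exp(\Omega(m/n^2))$. $\square$

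Take $n=\sqrt{m/(K\log m)}$, rounded down, for a large enough constant $K$. Then polynomial communication allows a ratio of only $O((\log m/m)^{1/4})$. The same holds with more bidders, since the extra bidders can have the zero valuation.

### 3.3 Why Truthfulness in Expectation Needs More

The argument above compares two reports under the same coins. In expectation it breaks down. A mechanism could keep a flexible bidder honest by giving her one item for sure. She prefers this to a small chance of winning $P_{i,1}$.

We cannot prevent such compensation at any single type. Instead we arrange the types in a chain. Compensation then accumulates along the chain until the mechanism cannot afford it.

## 4 Main Result: A Separation for Truthfulness in Expectation

**Theorem 4.1.** *Let $n\ge2$ and $\varepsilon,\delta\in(0,1]$. There is an $L=O\big(\frac1{\varepsilon\delta}\log\frac n{\varepsilon\delta}\big)$ such that the following holds whenever $m\ge K_0n^2L^2\log(n/\delta)$. Every truthful-in-expectation mechanism for $n$ bidders in $\mathsf{SingleM}^\varepsilon$ with ratio greater than $\frac{1+\delta}n$ has cost*
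$$\exp\Big(\Omega\Big(\frac m{n^2L^2}\Big)\Big).$$

A second-price auction of the grand bundle has ratio $\frac1n$, so the threshold is tight. Taking $\delta=1$ and choosing $n$ appropriately gives the separation.

**Corollary 4.2.** *Fix $\varepsilon\in(0,1]$, and consider at least $\sqrt m$ bidders in $\mathsf{SingleM}^\varepsilon$. A truthful-in-expectation mechanism of cost $\mathrm{poly}(m)$ has ratio $O(\log^{3/2}m/\sqrt m)$. For fixed $\gamma\in(0,\frac12)$, a ratio of $m^{-1/2+\gamma}$ requires cost $\exp(\Omega(m^{2\gamma}/\log^2m))$.*

### 4.1 Proof Outline

We first define a distribution over profiles. We then show that truthfulness forces nearly all winners to receive their bonuses; this step does not involve communication. Finally, Lemma 3.2 limits the number of bonuses.

### 4.2 Description of the Class of Valuations

Set
$$\eta=\frac{\varepsilon\delta}8,\qquad J=1+\Big\lceil\frac2\eta\ln\frac{16n}{\varepsilon\delta}\Big\rceil,\qquad L=J+1.$$
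Use the construction of Section 3.1, where $\Delta$ is the largest even integer that is at most $m/(n^2L^2)$. Let $Q_{i,j}=P_{i,1}\cup\dots\cup P_{i,j}$. For $j\in[J]$, *type $j$* of bidder $i$ is
$$v_{i,j}(T)=\mathrm I[T\supseteq Q_{i,j}]\cdot\Big(1+\varepsilon\cdot\mathrm I[T\text{ completes }(i,j+1)]\Big).$$
This valuation is monotone and lies in $\mathsf{SingleM}^\varepsilon$, whatever the lists are. The bidder *wins* if her bundle contains $Q_{i,j}$. She *receives her bonus* if she wins and her bundle also completes $(i,j+1)$.

The bundle $Q_{i,j+1}$ contains both $Q_{i,j}$ and $P_{i,j+1}$, so
$$v_{i,j}(Q_{i,j+1})=1+\varepsilon.\tag{1}$$
Different bidders' chains are disjoint. Hence $\mathrm{OPT}=(1+\varepsilon)n$ for every choice of types.

Choose the types independently of each other and of the draw. Type $j$ has probability $\mu_j$, where $\mu_{j+1}=(1+\eta)\mu_j$. Since $1+\eta\ge e^{\eta/2}$,
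$$\mu_1\le(1+\eta)^{-(J-1)}\le\frac{\varepsilon\delta}{16n}.\tag{2}$$
These geometric weights allow a chain of only logarithmic length.

### 4.3 Truthfulness Implies "Winners Receive Bonuses"

**Lemma 4.3.** *Fix a truthful-in-expectation rule, the draw, a bidder $i$, and the other bidders' types. Over the type of $i$ and the coins, let $\bar x$ be the probability that she wins and $\bar y$ the probability that she receives her bonus. Then*
$$\Big(1-\frac\delta4\Big)\bar x\ \le\ \bar y+\frac\delta{4n}.$$

*Proof.* The other bidders' valuations do not depend on the type of $i$. When she has type $j$ and reports it, let $x_j$ be her probability of winning, $y_j\le x_j$ her probability of receiving her bonus, and $p_j$ her expected payment. Let $p_0$ be her expected payment when she reports the zero valuation. Define her normalized utility
$$u_j=x_j+\varepsilon y_j-p_j+p_0.$$

Type $j$ does not gain by reporting zero, so $u_j\ge0$. The zero type does not gain by reporting type $j$, so $p_j\ge p_0$. Therefore
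$$0\le u_j\le2x_j.\tag{3}$$

Now let $j\ge2$, and suppose type $j-1$ reports type $j$. With probability $x_j$ she obtains a superset of $Q_{i,j}$, which by (1) is worth $1+\varepsilon$ to her. Truthfulness gives
$$u_{j-1}\ \ge\ (1+\varepsilon)x_j-p_j+p_0\ =\ u_j+\varepsilon(x_j-y_j).\tag{4}$$

Multiply (4) by $\mu_j$ and sum over $j$. Using $\mu_j=(1+\eta)\mu_{j-1}$ and $u_J\ge0$,
$$\varepsilon\sum_{j=2}^J\mu_j(x_j-y_j)\ \le\ (1+\eta)\sum_{j=1}^{J-1}\mu_ju_j-\sum_{j=2}^J\mu_ju_j\ \le\ \mu_1u_1+\eta\sum_{j=1}^J\mu_ju_j.$$
The missing term $\varepsilon\mu_1(x_1-y_1)$ is at most $\mu_1$. Adding it, we obtain
$$\varepsilon(\bar x-\bar y)\ \le\ \mu_1(1+u_1)+\eta\sum_{j=1}^J\mu_ju_j.\tag{5}$$
By (3), the right side is at most $3\mu_1+2\eta\bar x$. Divide by $\varepsilon$, and use (2) and $2\eta/\varepsilon=\delta/4$. $\square$

### 4.4 "Winners Receive Bonuses" Implies High Communication

*Proof of Theorem 4.1.* Over the draw, the types and the coins, let $\mathsf X$ be the expected number of winners and $\mathsf Y$ the expected number of bonuses. Averaging Lemma 4.3 and summing over bidders gives
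$$(1-\delta/4)\,\mathsf X\le\mathsf Y+\delta/4.$$

Suppose the cost satisfies $C+2\le\delta N/(4\kappa n^2)$. Condition on the types $j_1,\dots,j_n$. The valuation of bidder $i$ is a function of $P_{i,1},\dots,P_{i,j_i}$ and the lists of slot $(i,j_i+1)$. So Lemma 3.2 applies with $\ell_i=j_i+1$. Every bidder who receives her bonus is counted in $W$, so $\mathsf Y\le1+\delta/4$. Therefore
$$\mathsf X\le\frac{1+\delta/2}{1-\delta/4}\le1+\delta.$$

The expected welfare is at most $(1+\varepsilon)\mathsf X$, and every profile has optimum $(1+\varepsilon)n$. So on some profile the ratio is at most $(1+\delta)/n$.

A better ratio thus forces $C>\delta N/(4\kappa n^2)-2$. By the assumption on $m$, this is $\exp(\Omega(m/(n^2L^2)))$. $\square$

**Remark 4.4.** The proof tolerates approximate truthfulness. Suppose a misreport can gain at most an $\frac{\varepsilon\delta}8$ fraction of the expected true value of the bundle it obtains. Then (3) still holds, and (4) loses at most $\frac{\varepsilon\delta}4x_j$. The theorem follows with threshold $\frac{1+2\delta}n$.

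A small change handles sums of subadditive and single-minded valuations.

**Corollary 4.5.** *With at least $m^{1/4}$ bidders in $\mathsf{SubAdd}+\mathsf{SingleM}$, a truthful-in-expectation mechanism of cost $\mathrm{poly}(m)$ has ratio $O(\log^{3/4}m/m^{1/4})$.*

*Proof.* Use $n$ bidders with $\varepsilon=1/n$ and $\delta=1$, and add $\varepsilon\cdot\mathrm I[T\ne\emptyset]$ to every type. Each type is now $\mathrm I[T\supseteq Q_{i,j}]$ plus a valuation whose values on nonempty sets lie in $[\varepsilon,2\varepsilon]$. So it belongs to the class.

Include the expectation of the added term in $u_j$. This term is the same function for all types, so (4) and (5) still hold. Inequality (3) becomes $0\le u_j\le2x_j+\varepsilon$. Then (5) gives
$$\bar x-\bar y\ \le\ \frac{4\mu_1}\varepsilon+\frac{\bar x}4+\eta\ \le\ \frac{\bar x}4+\frac3{8n}.$$
If $C+2\le N/(4\kappa n^2)$, then $\mathsf Y\le\frac54$ and so $\mathsf X\le\frac{13}6$. The expected welfare is at most $(1+\varepsilon)\mathsf X+1<5$, while $\mathrm{OPT}\ge n$.

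Here $L=O(n\log n)$. For a polynomial cost $C$, the condition on $C$ holds for some $n=\Theta(m^{1/4}/\log^{3/4}m)$. Give any further bidders the zero valuation. $\square$

## 5 Supplemental Result: A Matching Mechanism for $\mathsf{SubAdd}\cup\mathsf{SingleM}$

The exponent $\frac14$ from Section 3.2 is optimal.

**Theorem 5.1.** *There is a universally truthful mechanism for $\mathsf{SubAdd}\cup\mathsf{SingleM}$ with $\mathrm{poly}(m,n)$ communication and ratio $\Omega\big(m^{-1/4}/\log^4(2mn)\big)$.*

The hard case is when single-minded bidders hold nearly all the welfare, since one careless sale can block many of them. We use a sample of bidders to prevent this in two ways. Item prices make subadditive purchasers rare. Withholding a random part of the sample's best packing excludes single-minded purchasers who would block too much.

### 5.1 Description of the Mechanism

Call a bidder *single-minded* if her valuation is a nonzero member of $\mathsf{SingleM}$, and *subadditive* otherwise. Let $\Lambda=\lceil\log(mn)\rceil+7$ and $\beta=2^{-12}/\Lambda$. Ties are broken by a fixed rule. The mechanism picks one of three branches uniformly at random.

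In Branches 2 and 3, each bidder independently becomes a *reporter* or a *buyer*, with equal probability. Reporters receive nothing and pay nothing. Let $V$ be the largest value of a reporter for $[m]$. If there is no reporter or $V=0$, nothing is sold. Otherwise set $p=2^{-z}V$ for a uniformly random $z\in\{0,\dots,\Lambda-1\}$.

**Branch 1.** Sell $[m]$ by a second-price auction.

**Branch 2.** In a fixed order, each buyer takes her favorite set of unsold items at price $p$ per item.

**Branch 3.**

- **(a) Set prices.** Start with price $\pi_e=p/m$ on each item $e$. Repeat the following while some unused subadditive reporter has a set $T$ with $v(T)>p+\pi(T)$. She names a set maximizing $v(T)-\pi(T)$, the prices on that set are doubled, and she is marked used.
- **(b) Withhold items.** Let $I$ be a largest set of single-minded reporters with values at least $4p$ and pairwise disjoint bundles. Stop if $I=\emptyset$. Otherwise set $s=\lceil4m/|I|\rceil$, and withhold each bundle of $I$ independently with probability $\beta$.
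- **(c) Sell.** Visit the buyers in uniformly random order. Each may buy one set $T$ of at most $s$ items, none withheld or sold, for $p+\pi(T)$. She buys her favorite such set if its utility is positive.

Fix the coins. A reporter's outcome does not depend on her report. A buyer chooses her favorite option from a menu that she cannot influence. So the mechanism is universally truthful. Step (a) has at most $n$ iterations, so the communication is polynomial.

### 5.2 The Easy Cases

Let $i^*$ be a bidder with the largest value $V^*$ for $[m]$, and assume $V^*>0$. Let $\mathrm{OPT}_{\rm sub}$ be the optimal welfare of the subadditive bidders alone. Branch 1 obtains welfare $V^*$. The next lemma is the standard analysis of a uniform price.

**Lemma 5.2.** *Branch 2 has expected welfare at least $(\mathrm{OPT}_{\rm sub}-2V^*)/(8\Lambda)$.*

*Proof.* Let $(O_i)$ attain $\mathrm{OPT}_{\rm sub}$, and put $\lambda_z=2^{-z}V^*$. For a subadditive bidder $i$, let $D_{i,z}$ maximize $v_i(T)-\lambda_z|T|$ over $T\subseteq O_i$, and let $w_{i,z}$ be the maximum value. Then:

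- $w_{i,0}=0$;
- $w_{i,z}-w_{i,z-1}\le\lambda_z|D_{i,z}|$, because $D_{i,z}$ is also available at price $\lambda_{z-1}=2\lambda_z$;
- $w_{i,\Lambda-2}\ge v_i(O_i)-\lambda_{\Lambda-2}|O_i|$.

Since $m\lambda_{\Lambda-2}\le V^*$, summing gives
$$\sum_{z=1}^{\Lambda-2}\ \sum_{i\ne i^*}\lambda_z|D_{i,z}|\ \ge\ \mathrm{OPT}_{\rm sub}-2V^*.$$

By subadditivity and optimality, every $T\subseteq D_{i,z}$ satisfies
$$v_i(T)\ge v_i(D_{i,z})-v_i(D_{i,z}\setminus T)\ge\lambda_z|T|.$$
Suppose $i^*$ is a reporter and $p=\lambda_z/2$. Let $R$ be the set of all items sold. The revenue is $p|R|$, and each subadditive buyer $i$ has utility at least $p|D_{i,z}\setminus R|$. So the welfare is at least $\frac12\lambda_z\sum_{i\text{ buyer}}|D_{i,z}|$.

Bidder $i^*$ is a reporter with probability $\frac12$, each other bidder is a buyer with probability $\frac12$, and each price has probability $1/\Lambda$. The lemma follows. $\square$

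Put $\rho=m^{1/4}$ and $\Gamma=K\rho\Lambda^3$, where $K$ is a sufficiently large absolute constant used only in the analysis. If $V^*\ge\mathrm{OPT}/(4\Gamma)$, then Branch 1 proves the theorem. Otherwise, if $\mathrm{OPT}_{\rm sub}\ge\mathrm{OPT}/\Gamma$, then Branch 2 does. So assume from now on that $V^*$ and $\mathrm{OPT}_{\rm sub}$ are both at most $\mathrm{OPT}/\Gamma$.

### 5.3 Analysis of Branch 3

**Choosing the price.** The single-minded bidders alone can obtain welfare at least $\mathrm{OPT}/2$. At most $m$ of them win. So winners with value at most $V^*/(4m)$ contribute at most $\mathrm{OPT}/4$. The other winners fall into at most $\Lambda$ ranges of the form $(4p,8p]$, where $p=2^{-z}V^*$ and $3\le z\le\Lambda-1$. One of these ranges contributes at least $\mathrm{OPT}/(4\Lambda)$.

Fix this $z$ and $p$. We analyze the branch as if it always used this $p$. It does so whenever it picks $z$ and $i^*$ is a reporter.

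Let $k\le m$ be the largest number of single-minded bidders with values at least $4p$ and pairwise disjoint bundles. Then $kp\ge\mathrm{OPT}/(32\Lambda)$. Using also $p\le V^*\le\mathrm{OPT}/\Gamma$, we get
$$\mathrm{OPT}_{\rm sub}\le\frac{32kp}{K\rho\Lambda^2},\qquad k\ge\frac{K\rho\Lambda^2}{32}.\tag{6}$$

**Step (a) is short.** A price is doubled only while it is below $V^*\le2^\Lambda p$. So each item lies in at most $2\Lambda$ named sets. Give each named set $T_i$ weight $1/(2\Lambda)$ in Theorem 2.2. This shows that $\sum_iv_i(T_i)\le4\Lambda\,\mathrm{OPT}_{\rm sub}$.

Each named set has value greater than $p$, and greater than the increase in $\pi([m])$ that it causes. By (6), the number of iterations is therefore at most
$$U:=\frac{128k}{K\rho\Lambda},$$
and the final prices satisfy $\pi([m])\le p+Up\le kp/16$. Also by (6), $U\ge1$.

**Good events.** Put $h=\Lambda/\beta=2^{12}\Lambda^2$ and $q=\lfloor k/(64h\rho)\rfloor$. By (6), $q\ge1$.

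A *state* consists of the prices $\pi$, the size limit $s$, and the set of available items. A bidder is *interested* in a state if she could buy some set there with positive utility.

A *description* consists of a value of $|I|$ and a sequence of at most $D=U+2\beta k+q$ bidders. Each bidder in the sequence is labeled as a price updater, the owner of a withheld bundle, or a purchaser. Replaying these bidders' actions with their true valuations determines a state; we discard descriptions that cannot be replayed. The collection of descriptions does not depend on who is a reporter. Its size is at most
$$n(3n+1)^D\le e^{(D+1)\Lambda}\le e^{k/1024},$$
because $(D+1)\Lambda\le256k/K+k/2048+k/2^{18}$.

We claim that each of the following events fails with probability at most $\frac1{100}$, once $K$ is large.

1. *$|I|\ge k/4$.* Apply the Chernoff bound to a fixed packing of size $k$.
2. *After step (a), fewer than $4U\Lambda$ subadditive buyers have a set $T$ with $v(T)>p+\pi(T)$.* There are at most $2^{U\Lambda}$ sequences of at most $U$ updaters. Fix one that leaves at least $4U\Lambda$ subadditive bidders outside the sequence with such a set. Step (a) can end with this sequence only if all those bidders are buyers. This has probability at most $2^{-4U\Lambda}$.
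3. *In every described state with at least $k/32$ interested single-minded bidders, at least $k/128$ of them are buyers.* For one state, the Chernoff bound gives failure probability at most $e^{-k/512}$. Take a union bound over descriptions.
4. *At most $2\beta k$ bundles are withheld.* Apply the Chernoff bound, using $|I|\le k$.
5. *Every single-minded bidder whose bundle meets more than $h$ bundles of $I$ meets a withheld bundle.* The failure probability is at most $n(1-\beta)^h\le ne^{-\Lambda}$.

So with probability at least $\frac13$, all five events hold and $i^*$ is a reporter. Condition on any such outcome of steps (a) and (b). The order of the buyers remains uniform.

**Step (c) makes many sales.** At most $m/s\le|I|/4$ bundles of $I$ have more than $s$ items. At most $k/16\le|I|/4$ of them have item prices summing to more than $p$. The other members of $I$ number at least $k/8$. Each of them is interested as long as her bundle is available. By event 4, at most $k/32$ of their bundles are withheld.

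Say that a member of $I$ is *hit* when a sold set meets her bundle. Follow step (c) until $q$ sales have occurred or more than $k/16$ members have been hit.

Before this point the state has a description, and at least $\frac k8-\frac k{32}-\frac k{16}=\frac k{32}$ members of $I$ are interested. By event 3, at least $k/128$ single-minded buyers are interested. None of them has been visited yet. Indeed, a buyer who declined stays uninterested, and a single-minded buyer who purchased has made her own bundle unavailable.

Hence another sale occurs, and the purchaser is uniform among the interested unvisited buyers. There are two cases.

- A single-minded purchaser buys exactly her bundle, since item prices are positive. This bundle avoids all withheld items. By event 5, she hits at most $h$ members.
- By event 2, the purchaser is subadditive with probability at most $\frac{4U\Lambda}{k/128}=\frac{2^{16}}{K\rho}$. She hits at most $\min\{s,k\}$ members. Since $s\le17m/k$, this is at most $\sqrt{17m}\le5\rho^2$.

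For large $K$, each sale therefore hits at most $h+\rho\le2h\rho$ members in conditional expectation. The expected number of members hit by the time we stop is at most $2h\rho q\le k/32$. By Markov's inequality, with probability at least $\frac12$ at most $k/16$ are hit. In that case $q$ sales occur.

Each purchaser has value greater than $p$. The welfare is then at least
$$qp=\Omega\Big(\frac{kp}{\rho\Lambda^2}\Big)=\Omega\Big(\frac{\mathrm{OPT}}{m^{1/4}\Lambda^3}\Big).$$
The mechanism picks Branch 3 and the right $z$ with probability $1/(3\Lambda)$. This completes the proof of Theorem 5.1. $\square$

## References

- [AKS21] S. Assadi, T. Kesselheim, S. Singla. Improved truthful mechanisms for subadditive combinatorial auctions: Breaking the logarithmic barrier. SODA 2021.
- [AKSW20] S. Assadi, H. Khandeparkar, R. Saxena, S. M. Weinberg. Separating the communication complexity of truthful and non-truthful combinatorial auctions. STOC 2020.
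- [BGN03] Y. Bartal, R. Gonen, N. Nisan. Incentive compatible multi unit combinatorial auctions. TARK 2003.
- [DD09] S. Dobzinski, S. Dughmi. On the power of randomization in algorithmic mechanism design. FOCS 2009.
- [DNS06] S. Dobzinski, N. Nisan, M. Schapira. Truthful randomized mechanisms for combinatorial auctions. STOC 2006.
- [Dob11] S. Dobzinski. An impossibility result for truthful combinatorial auctions with submodular valuations. STOC 2011.
- [Dob16] S. Dobzinski. Computational efficiency requires simple taxation. FOCS 2016; arXiv:1604.01971.
- [DRV22] S. Dobzinski, S. Ron, J. Vondrák. On the hardness of dominant strategy mechanism design. STOC 2022.
- [DV11] S. Dughmi, J. Vondrák. Limitations of randomized mechanisms for combinatorial auctions. FOCS 2011.
- [DV12] S. Dobzinski, J. Vondrák. The computational complexity of truthfulness in combinatorial auctions. EC 2012.
- [Fei09] U. Feige. On maximizing welfare when utility functions are subadditive. SIAM J. Comput., 2009.
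- [KS92] B. Kalyanasundaram, G. Schnitger. The probabilistic communication complexity of set intersection. SIAM J. Discrete Math., 1992.
- [KV12] P. Krysta, B. Vöcking. Online mechanism design (randomized rounding on the fly). ICALP 2012.
- [LS05] R. Lavi, C. Swamy. Truthful and near-optimal mechanism design via linear programming. FOCS 2005.
- [Nis02] N. Nisan. The communication complexity of approximate set packing and covering. ICALP 2002.
- [NS06] N. Nisan, I. Segal. The communication requirements of efficient allocations and supporting prices. J. Econ. Theory, 2006.
- [Qiu26] F. V. Qiu. The hardness of dominant strategy mechanism design, revisited. arXiv:2610.06773.
- [QW24] F. V. Qiu, S. M. Weinberg. Settling the communication complexity of VCG-based mechanisms for all approximation guarantees. STOC 2024.
- [QWZ25] F. V. Qiu, S. M. Weinberg, Q. Zhang. The communication complexity of combinatorial auctions with additional succinct bidders. arXiv:2512.06585.
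- [Raz92] A. Razborov. On the distributional complexity of disjointness. Theoret. Comput. Sci., 1992.
- [RS26] A. Rubinstein, S. Singla. Improved combinatorial auctions with and without samples. arXiv:2610.17517.
- [RTV17] T. Roughgarden, I. Talgam-Cohen, J. Vondrák. When are welfare guarantees robust? APPROX 2017.
- [RTWZ24] S. Ron, C. Thomas, S. M. Weinberg, Q. Zhang. Communication separations for truthful auctions: Breaking the two-player barrier. FOCS 2024; arXiv:2409.08241.
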